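\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bS}{\mathbf{S}}

\title{A complete Schur--Weyl duality for the automorphism groups and the unitary groups of factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schur--Weyl duality between the automorphism group of a factor and the symmetric group is proved for every factor not of type ${\rm I}$. It is deduced from a classification of all continuous unitary representations of the unitary group of a von Neumann algebra without finite type ${\rm I}$ summands. For the hyperfinite ${\rm II}_1$-factor, the duality yields every continuous unitary representation of the automorphism group.
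\end{abstract}

\section{Introduction}

Let $M$ be a factor and $L^2(M)$ its standard form \cite{Haa}. No separability is assumed. The group $\Aut M$ has a canonical unitary representation $\fN$ on $L^2(M)$. On the subgroup $\Inn M$ of inner automorphisms it is given by $\fN(\Ad u)\xi=u\xi u^*$, where $u$ belongs to the unitary group $U(M)$. Put $L_0=L^2(M,\tr)\ominus\C 1$ if $M$ is finite, and $L_0=L^2(M)$ otherwise. Let $\fN_0^{\otimes k}$ be the diagonal action of $\Aut M$ on $L_0^{\otimes k}$. It commutes with the operators
$$\cP(s)(v_1\otimes\cdots\otimes v_k)=v_{s^{-1}(1)}\otimes\cdots\otimes v_{s^{-1}(k)},\qquad s\in\fS_k .$$

Nessonov and Sinel'shchikov \cite{NS} proved that these operators generate the commutant of $\fN_0^{\otimes k}(\Aut M)$ when $M$ is the hyperfinite ${\rm II}_1$-factor $R$. For other ${\rm II}_1$-factors with separable predual they obtained the case $k=1$. We show that neither hyperfiniteness nor a trace is needed.

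\begin{Th}\label{SW}
Let $M$ be a factor not of type ${\rm I}$, and let $\Inn M\subset G\subset\Aut M$ be a group. Then the $k!$ operators $\cP(s)$, $s\in\fS_k$, form a basis of the commutant of $\fN_0^{\otimes k}(G)$. For $k\ne k'$ the representations $\fN_0^{\otimes k}$ and $\fN_0^{\otimes k'}$ of $G$ are disjoint.
\end{Th}

For a partition $\lambda$ of $k\ge0$, let $\fN_\lambda$ be the representation of $\Aut M$ on the multiplicity space in $L_0^{\otimes k}$ of the irreducible representation $\lambda$ of $\fS_k$.

\begin{Co}\label{irr}
If $M$ is not of type ${\rm I}$, the representations $\fN_\lambda$ are nonzero, irreducible and pairwise inequivalent, even on $\Inn M$.
\end{Co}

The hypothesis is sharp. If $M=B(H)$ with $\dim H\ge2$, the symmetric square of $L_0$ is reducible. It properly contains an invariant line when $\dim H<\infty$, and otherwise it equals $(S^2H\otimes S^2\overline H)\oplus(\Lambda^2H\otimes\Lambda^2\overline H)$.

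The other two dualities of \cite{NS} extend as well. Let $M$ be of type ${\rm II}_1$, and let $\epsilon_i$ be the projection onto $\C1$ in the $i$-th factor of $L^2(M)^{\otimes k}$. The $\epsilon_i$ and the $\cP(s)$ generate a representation of the symmetric inverse semigroup $\mathscr I_k$. For $k=\infty$ the tensor product is taken with respect to the vector $1$.

\begin{Th}\label{inverse}
For every ${\rm II}_1$-factor $M$ and every group $\Inn M\subset G\subset\Aut M$, the commutant of $\fN^{\otimes k}(G)$ is generated by $\mathscr I_k$ if $k<\infty$, and by $\cP(\fS_\infty)$ if $k=\infty$.
\end{Th}

Both theorems come from a description of the whole representation theory of $U(M)$. Now let $M$ be a von Neumann algebra, and give $U(M)$ the $\sigma$-strong topology. A \emph{representation} of a topological group always means a strongly continuous unitary representation.

A \emph{$(p,q)$-module} over $M$ is a Hilbert space $\cH$ with normal unital $*$-representations $l_1,\dots,l_p$ and normal unital $*$-antirepresentations $r_1,\dots,r_q$ of $M$, whose ranges mutually commute. It carries the representation
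$$\pi_\cH(u)=l_1(u)\cdots l_p(u)\,r_1(u^*)\cdots r_q(u^*),\qquad u\in U(M).$$
Let $C_{ij}$ be the projection onto $\{\xi: l_i(x)\xi=r_j(x)\xi\text{ for all }x\in M\}$. It commutes with $\pi_\cH$, so the \emph{traceless part} $\cH_0=\bigcap_{i,j}\ker C_{ij}$ is invariant.

The module is \emph{symmetric} if it is equipped with a representation $V$ of $\fS_{p,q}=\fS_p\times\fS_q$ such that
$$V(s,t)\,l_i(x)=l_{s(i)}(x)V(s,t),\qquad V(s,t)\,r_j(x)=r_{t(j)}(x)V(s,t).$$
In this case $\bS(\cH)$ denotes the representation of $U(M)$ on the $V$-fixed vectors of $\cH_0$. A \emph{morphism} of symmetric modules is a bounded operator intertwining the $l_i$, the $r_j$ and $V$.

\begin{Th}\label{main}
Let $M$ be a von Neumann algebra without direct summands of type ${\rm I}_n$, $n<\infty$.
\begin{description}
\item[a)] Every representation of $U(M)$ is equivalent to $\bigoplus_{p,q\ge0}\bS(\cH^{p,q})$ for some symmetric $(p,q)$-modules $\cH^{p,q}$.
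\item[b)] Let $\cH$ and $\cK$ be symmetric modules of types $(p,q)$ and $(p',q')$. If the types differ, then $\bS(\cH)$ and $\bS(\cK)$ are disjoint. If they agree, every intertwining operator $\bS(\cH)\to\bS(\cK)$ is the restriction of a unique morphism $\cH\to\cK$.
\end{description}
\end{Th}

Thus the modules $\cH^{p,q}$ are unique up to isomorphism, and every representation of $U(M)$ is a direct sum of norm continuous ones. The hypothesis is necessary for {\bf b)}. Suppose that $M$ has a summand $\mathbb M_n\otimes Z$, with $Z$ abelian and acting on $H$. Then $(\C^n)^{\otimes(n+1)}\otimes H$, with $V(s)=\operatorname{sgn}(s)\cP(s)\otimes1$, is a nonzero symmetric $(n+1,0)$-module on which $\bS$ vanishes. We do not consider {\bf a)} for such algebras.

Finally, in the setting of \cite{NS} the representations $\fN_\lambda$ exhaust the unitary dual. Give $\Aut R$ the strong operator topology coming from $L^2(R)$.

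\begin{Th}\label{AutR}
Every representation of $\Aut R$ is a direct sum of copies of the representations $\fN_\lambda$. In particular, $\Aut R$ is a group of type ${\rm I}$. It has property {\rm(T)}, with a Kazhdan set of two elements.
\end{Th}

For $M=B(\ell^2)$, Theorem \ref{main} is the theorem of Kirillov and Olshanski \cite{Kir,Ols}; see also \cite{Neeb}. Commutative counterparts of Theorems \ref{main} and \ref{AutR} are due to Solecki \cite{Sol} and Neretin \cite{Ner}. For ${\rm II}_1$-factors, Enomoto and Izumi \cite{EI} classified the finite factor representations of $U(M)$. Nessonov \cite{Nes} found the algebra generated by $\pi_\cH$ when the left and right actions are on different tensor factors $L^2(M)$. Belti\c t\u a and Neeb \cite{BN1,BN2} studied Schur--Weyl theory and polynomial representations for $C^*$-algebras. We know of no earlier classification of all representations of $U(M)$ for an algebra of type ${\rm II}$ or ${\rm III}$.

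Several ideas in the proof are borrowed. The use of vectors fixed by a small subgroup goes back to Olshanski. Extreme weight spaces are a standard tool for Lie algebras over associative algebras \cite{JN,MNS}. The average over $U(n)$ in Lemma \ref{Casimir} is taken from \cite{Nes}. The principal new step is Proposition \ref{bounded}, which gives norm continuity without approximating $M$ by matrix algebras.

\section{Proof of Theorem \ref{main}}\label{secmain}

The algebra $M$ is the sum of an algebra of type ${\rm II}_1$ and a properly infinite one, so it contains a unital copy of $R$. In this copy fix a generating chain of matrix algebras $\mathbb M_2\subset\mathbb M_4\subset\cdots$, with matrix units $e_{ab}=e_{ab}^{(n)}\in\mathbb M_n$ such that
$$e^{(n)}_{aa}=e^{(2n)}_{2a-1,2a-1}+e^{(2n)}_{2a,2a}.$$
In this section $n$ is a power of $2$, called the \emph{level}, and $U(n)$ is the unitary group of $\mathbb M_n$. We have $M=\mathbb M_n\otimes N$ with $N=\mathbb M_n'\cap M$. For fixed $a$, the projections $e_{aa}^{(n)}$ tend strongly to $0$.

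We will use several times that the closed convex hull of an orbit of a unitary group contains a fixed vector, namely its element of least norm.

\subsection{Existence of a norm continuous subrepresentation}

\begin{Prop}\label{bounded}
Every nonzero representation $(\pi,H)$ of $U(M)$ has a nonzero subrepresentation which is continuous for the norm topologies.
\end{Prop}

For $x=-x^*\in M$, let $\partial\pi(x)$ be the skew-adjoint generator of $t\mapsto\pi(\exp tx)$. For any $x\in M$ put $\delta(x)=\partial\pi(x-x^*)$. The next lemma is a standard consequence of the Trotter formula.

\begin{Lm}\label{linear}
For $\xi\in H$, the set $\{x:\xi\in\dom\delta(x)\}$ is a real subspace of $M$, and $x\mapsto\delta(x)\xi$ is real linear on it.
\end{Lm}

\begin{proof}
Let $x,y$ be skew-adjoint, let $\xi$ be in the domains of both generators, and put $\zeta=\partial\pi(x)\xi+\partial\pi(y)\xi$. For $u_m=\exp(tx/m)\exp(ty/m)$ we have $m(\pi(u_m)\xi-\xi)\to t\zeta$ and
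$$\pi(u_m^m)\xi-\xi=\sum_{j=0}^{m-1}\pi(u_m^j)\bigl(\pi(u_m)\xi-\xi\bigr).$$
Since $u_m^{\lfloor ms\rfloor}\to\exp st(x+y)$ in norm for $0\le s\le 1$, we obtain in the limit
$$\pi(\exp t(x+y))\xi-\xi=\int_0^t\pi(\exp s(x+y))\zeta\,ds .$$
Hence $\partial\pi(x+y)\xi=\zeta$.
\end{proof}

For a projection $f$ put $U_f=U(fMf)+(1-f)$. Let $f_n=e_{11}^{(n)}$. Denote by $\mathcal D_n$ the space of $U_{f_n}$-fixed vectors which lie in $\dom\delta(e_{a1})$ for $a=2,\dots,n$. The quadratic form
$$Q_n(\xi)=\sum_{a=2}^n\|\delta(e_{a1})\xi\|^2,\qquad\xi\in\mathcal D_n,$$
is closed. We do not assert that it is densely defined.

\begin{Lm}\label{frame}
Let $f=f_n$ and $\xi\in\mathcal D_n$. Then $\xi\in\dom\delta(x)$ for all $x\in(1-f)Mf$. For every finite family $x_j\in(1-f)Mf$ with $\sum_j x_jx_j^*=1-f$,
\begin{equation}\label{Qframe}
Q_n(\xi)=\sum_j\|\delta(x_j)\xi\|^2 .
\end{equation}
The form $Q_n$ and its domain are invariant under $\pi(U_{1-f})$. For every level $n'\geq n$ we have $\xi\in\mathcal D_{n'}$ and $Q_{n'}(\xi)=Q_n(\xi)$.
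\end{Lm}

\begin{proof}
For $v\in U(fMf)$ and $x\in(1-f)Mf$, the operator $\pi(v^*+1-f)$ fixes $\xi$ and conjugates $\delta(x)$ to $\delta(xv)$. The elements $e_{a1}v$, $a\geq2$, span $(1-f)Mf$ over $\mathbb R$. So Lemma \ref{linear} gives the first assertion.

The real bilinear form $b(x,y)=\operatorname{Re}\langle\delta(x)\xi,\delta(y)\xi\rangle$ on $(1-f)Mf$ satisfies $b(xv,yv)=b(x,y)$. The unitaries span $fMf$ over $\mathbb R$, so $b(xz,y)=b(x,yz^*)$ for all $z\in fMf$. If also $\sum_i y_iy_i^*=1-f$, then
$$\sum_jb(x_j,x_j)=\sum_{i,j}b(y_iy_i^*x_j,x_j)=\sum_{i,j}b(y_i,x_jx_j^*y_i)=\sum_ib(y_i,y_i).$$
This proves \eqref{Qframe}.

If $u\in U_{1-f}$, then $\pi(u)$ commutes with $\pi(U_f)$, and $\delta(x)\pi(u)=\pi(u)\delta(u^*x)$. The invariance now follows from \eqref{Qframe} with the family $u^*e_{a1}$.

Finally, consider the matrix units $e_{a1}^{(n')}$. For $a\le n'/n$ they lie in $fMf$, so that $\delta(e_{a1}^{(n')})\xi=0$. The remaining ones form a family as in \eqref{Qframe}.
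\end{proof}

For a projection $e\in M$ and $c>0$, let $H_c(e)$ be the range of the projection
\begin{equation}\label{Fourier}
\sum_{|k|\le c}\int_{\mathbb T}z^{-k}\,\pi(ze+1-e)\,dz ,
\end{equation}
where $dz$ is the normalized Haar measure. Let $A_n$ be the positive self-adjoint operator in $\overline{\mathcal D_n}$ associated with $Q_n$. Let $K_{n,c}\subset\mathcal D_n$ be its spectral subspace for $[0,c]$.

\begin{Lm}\label{spec}
For every projection $e\le1-f_n$ we have $K_{n,c}\subset H_c(e)$.
\end{Lm}

\begin{proof}
Every projection $g\in M$ is a finite sum of orthogonal projections subequivalent to $f=f_n$. Indeed, put $F_a=e_{11}+\dots+e_{aa}$ and $F_0=0$. By Kaplansky's formula, $g\wedge F_a-g\wedge F_{a-1}\precsim e_{aa}$.

Apply this to $e$ and to $1-f-e$. We obtain nonzero partial isometries $x_j\in(1-f)Mf$ such that the projections $x_jx_j^*$ add up to $1-f$, and some of them add up to $e$. These projections generate a torus in $U_{1-f}$, which preserves $K_{n,c}$ by Lemma \ref{frame}. Let $\xi\in K_{n,c}$ be a unit eigenvector of this torus, of weight $(k_j)$. It suffices to prove that $\sum_j|k_j|\le c$.

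The element $x_j$ generates a copy of $\mathbb M_2$, and thus a copy of $SU(2)$ in $U(M)$. As $\xi$ is $U_f$-fixed, it has weight $k_j$ for $x_jx_j^*-x_j^*x_j$. On each isotypic component of this $SU(2)$ we have $\delta(x_j)=E-E^*$, where $E$ is the raising operator. The corresponding component $\xi'$ of $\xi$ satisfies $[E,E^*]\xi'=k_j\xi'$ and $E\xi'\perp E^*\xi'$. Hence
$$\|\delta(x_j)\xi'\|^2=\|E\xi'\|^2+\|E^*\xi'\|^2\ge|k_j|\,\|\xi'\|^2 .$$
Summing over the components and over $j$, we get $\sum_j|k_j|\le Q_n(\xi)\le c$.
\end{proof}

To find a nonzero vector in some $\mathcal D_n$ we use the following fact about compact groups. Its proof is postponed to Section \ref{secsmooth}.

\begin{Prop}\label{smooth}
Let $n\ge4$. Let $K=U(3)$ act on the first three coordinates of $\C^n$, and $L=U(n-1)$ on the last $n-1$ coordinates. Let $\sigma$ be a representation of $U(n)$ and $\xi$ a $K$-fixed vector. Then for every $h\in C^\infty(L)$, the vector $\sigma(h)\xi=\int_Lh(v)\sigma(v)\xi\,dv$ lies in the domain of the generator of every one-parameter subgroup of $U(n)$.
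\end{Prop}

\begin{proof}[Proof of Proposition \ref{bounded}]
Put $g_n=e^{(n)}_{11}+e^{(n)}_{22}+e^{(n)}_{33}$. Since $g_n\to0$ strongly, the groups $U_{g_n}$ eventually lie in any given neighbourhood of $1$. So for some level $m\geq4$, the $U_{g_m}$-orbit of a given unit vector stays within distance $1/2$ of that vector. Hence there is a nonzero $U_{g_m}$-fixed vector $\xi$.

Choose $h\in C^\infty(U(m-1))$ with $\eta=\pi(h)\xi\ne0$, and normalize so that $\|\eta\|=1$. The group $U(m-1)$ commutes with $U_{f_m}$, so $\eta$ is $U_{f_m}$-fixed. By Proposition \ref{smooth}, $\eta\in\mathcal D_m$.

Fix $c>4Q_m(\eta)$. For $n\ge m$ let $\eta_n$ be the projection of $\eta$ onto $K_{n,c}$. By Lemma \ref{frame},
$$\|\eta-\eta_n\|^2\le Q_n(\eta)/c=Q_m(\eta)/c<1/4 .$$
So a weak cluster point $\zeta$ of $(\eta_n)$ is nonzero. The projections $1-f_n$ increase. Hence Lemma \ref{spec} gives $\zeta\in H_c(e)$ whenever $e\le1-f_n$ for some $n$.

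Now let $e\in M$ be any projection. Put $a_n=(1-f_n)e(1-f_n)$, and let $e_n\leq 1-f_n$ be the spectral projection of $a_n$ for $[1/2,1]$. Since $a_n\to e$ strongly and $|e_n-a_n|\le2(a_n-a_n^2)$, we have $e_n\to e$ strongly. By \eqref{Fourier} and dominated convergence, $\zeta\in H_c(e)$.

Thus $H_c=\bigcap_eH_c(e)$ is a nonzero invariant subspace. On it, $\|\pi(\exp ite)-1\|\le c|t|$ for every projection $e$. Every $x\in M$ with $0\le x\le1$ is a sum $\sum_{j\geq1}2^{-j}e_j$ with commuting projections $e_j$. So the same estimate holds with $x$ in place of $e$, and $\pi$ is norm continuous on $H_c$.
\end{proof}

\subsection{The extreme weight space}

In this subsection $(\pi,H)$ is a representation which is also norm continuous. It is then a smooth homomorphism of Banach--Lie groups. Its complexified derivative $d\pi:M\to B(H)$ is a bounded Lie algebra homomorphism preserving adjoints.

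At level $n$ put $E_{ab}(x)=d\pi(e_{ab}\otimes x)$ for $x\in N$, and $E_{ab}=E_{ab}(1)$. Then
$$[E_{ab}(x),E_{cd}(y)]=\delta_{bc}E_{ad}(xy)-\delta_{ad}E_{cb}(yx).$$
For $w\in\mathbb Z^n$ put $H_w=\{\xi:E_{aa}\xi=w_a\xi\text{ for all }a\}$, and call $w$ a \emph{weight} if $H_w\ne0$. Every weight satisfies $|w|:=\sum_a|w_a|\le\|d\pi\|$. For $a\neq b$, the operator $E_{ab}(x)$ raises $w_a$ by one and lowers $w_b$ by one. Let
$$w^{p,q}=(\underbrace{1,\dots,1}_p,\underbrace{-1,\dots,-1}_q,0,\dots,0).$$

\begin{Lm}\label{weights}
If $H\ne0$, there are $p,q\ge0$ such that, at every level $n\ge p+q$, all weights satisfy $|w|\le p+q$ and $w^{p,q}$ is a weight.
\end{Lm}

\begin{proof}
Choose a weight $w$ with $|w|$ maximal among all levels. Let $p$ be the sum of its positive entries and $-q$ the sum of its negative entries. At a higher level, $H_w$ splits into weight spaces whose weights have the block sums $w_a$. By maximality there is no cancellation within a block, so $p$ and $q$ are unchanged.

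We may thus assume that the level is at least $p+q$. If $|w_a|\ge2$, then $w_b=0$ for some $b$. By the representation theory of $\mathfrak{sl}_2$, moving one unit from the place $a$ to the place $b$ gives a weight again. Repeating this and permuting the entries, we obtain $w^{p,q}$ at all sufficiently high levels. To descend to a level $n\geq p+q$, permute the entries so that each of the first $p+q$ blocks receives one nonzero entry, and take the block sums.
\end{proof}

For $g=(s,t)\in\fS_{p,q}$, let $u_g\in U(n)$ be the matrix of the permutation $i\mapsto s(i)$, $p+j\mapsto p+t(j)$, which fixes the remaining indices.

\begin{Prop}\label{extreme}
Let $n\ge p+q+\|d\pi\|+2$, and suppose that all weights of level $n$ have norm at most $p+q$. Let $w=w^{p,q}$, and let $P$ be the projection onto $H_w$. Then the restrictions to $H_w$ of
$$l_i(x)=E_{ii}(x),\qquad r_j(x)=-E_{p+j,p+j}(x),\qquad V(g)=\pi(u_g)$$
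make $H_w$ a symmetric $(p,q)$-module over $N$. For every $u\in U(M)$, the operator $P\pi(u)|_{H_w}$ lies in the norm closure of the unital algebra $\mathcal A$ generated by these restrictions.
\end{Prop}

\begin{proof}
We first show that
\begin{equation}\label{kill}
E_{ab}(x)H_w=0\qquad\text{if }w_a\ge0\ge w_b .
\end{equation}
For $a\ne b$, the shifted weight would have norm $p+q+2$. Next let $a\neq b$ and $w_a=w_b=0$. The commutator of $E_{ab}(x)$ and $E_{ba}$ shows that $E_{aa}(x)=E_{bb}(x)$ on $H_w$. If $x$ is a projection, this common restriction is self-adjoint with integer spectrum. Summing over the $n-p-q$ zero places, we see that its norm is at most $\|d\pi\|/(n-p-q)<1$. So it vanishes. The projections span a norm dense subspace of $N$, and \eqref{kill} follows. The same argument applies to every permutation of $w$.

Fix $c$ with $w_c=0$, and let $w_a=w_b=1$. The operator $E_{ca}(y)$ maps $H_w$ into the weight space of a permutation of $w$ with zero at the place $a$. So $E_{aa}(x)E_{ca}(y)=0$ on $H_w$, and therefore $E_{ca}(y)E_{aa}(x)=E_{ca}(yx)$ there. By \eqref{kill}, $E_{bc}E_{ca}(y)=E_{ba}(y)$ on $H_w$. Applying $E_{bc}$ to the previous identity, we get
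\begin{equation}\label{left}
E_{ba}(y)E_{aa}(x)=E_{ba}(yx)\quad\text{on }H_w\qquad(w_a=w_b=1).
\end{equation}
The same computation with $E_{ac}(y)$ and $E_{cb}$ gives
\begin{equation}\label{right}
-E_{ab}(y)E_{aa}(x)=E_{ab}(xy)\quad\text{on }H_w\qquad(w_a=w_b=-1).
\end{equation}
Taking $a=b$, we see that the $l_i$ are unital $*$-representations and the $r_j$ are unital $*$-antirepresentations. They commute, and $V$ permutes them as required. For $v_1,\dots,v_n\in U(N)$, exponentiation gives
\begin{equation}\label{diag}
\pi\bigl(\operatorname{diag}(v_1,\dots,v_n)\bigr)|_{H_w}=\prod_il_i(v_i)\prod_jr_j(v_{p+j}^*).
\end{equation}
If a net of projections $x_\alpha\in N$ decreases to $0$, then $1-2x_\alpha\to1$ in $U(N)$. By \eqref{diag} and the strong continuity of $\pi$, the $l_i$ and $r_j$ are normal.

Every unitary in $M$ is an exponential. So it remains to prove that $PX|_{H_w}\in\mathcal A$ for every product $X$ of elements of $d\pi(M)$. Write $M=\mathfrak n\oplus\mathfrak l\oplus\mathfrak p$, where the summands are spanned by the spaces $e_{ab}\otimes N$ with
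$$w_a<w_b,\qquad w_a=w_b\ne0,\qquad w_a\ge0\ge w_b,$$
respectively. By \eqref{kill}, $d\pi(\mathfrak p)P=0$. Since $\mathfrak n^*\subset\mathfrak p$, also $P\,d\pi(\mathfrak n)=0$. Interchanging two factors changes a product by a shorter product. Moving the factors from $\mathfrak n$ to the left and those from $\mathfrak p$ to the right, we reduce by induction to the case where all factors of $X$ come from $\mathfrak l$.

Let $\mathcal B$ be the unital algebra generated by the $E_{ab}$ with $w_a=w_b\ne0$. Consider the span of the operators $BA:H_w\to H$ with $B\in\mathcal B$, $A\in\mathcal A$. It is stable under left multiplication by $d\pi(\mathfrak l)$. To see this, commute the new factor to the right through $B$, and then use \eqref{left} or \eqref{right} with $y=1$. So we may assume that $X\in\mathcal B$.

In every weight of $\mathcal BH_w$, the first $p$ entries add up to $p$ and the next $q$ entries add up to $-q$. By the bound on the norm, the former are nonnegative and the latter nonpositive. Hence every irreducible representation of $U(p)\times U(q)$ in $\overline{\mathcal BH_w}$ occurs in $(\C^p)^{\otimes p}\otimes(\overline{\C^q})^{\otimes q}$. It follows that, for $(\alpha,\beta)\in U(p)\times U(q)$, the operator $P\pi(\alpha,\beta)|_{H_w}$ is a polynomial in the entries of $\alpha$ and $\bar\beta$. This polynomial transforms by the character $w$ under left and right translations by the diagonal torus. So it contains only the monomials $\prod_i\alpha_{s(i)i}\prod_j\bar\beta_{t(j)j}$. Evaluating at $u_{(s,t)}$, we find that the coefficient of such a monomial is $V(s,t)$. Differentiation now shows that $PX|_{H_w}$ is a linear combination of the $V(g)$.
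\end{proof}

\subsection{The representations $\bS(\cH)$}

Let $\cH$ be a $(p,q)$-module over $M=\mathbb M_n\otimes N$. The representation $\pi_\cH$ is norm continuous, and $d\pi_\cH=\sum_il_i-\sum_jr_j$ has norm at most $p+q$. The matrix units give a decomposition
\begin{equation}\label{Morita}
\cH=(\C^n)^{\otimes p}\otimes(\overline{\C^n})^{\otimes q}\otimes\cH',\qquad \cH'=\prod_il_i(e_{11})\prod_jr_j(e_{11})\,\cH .
\end{equation}
Here $\cH'$ is a $(p,q)$-module over $N$. If $\cH$ is symmetric, then so is $\cH'$, and $V(g)=\cP(g)\otimes V'(g)$, where $\cP(g)$ permutes the finite dimensional factors. Every symmetric module over $N$ arises in this way. The morphisms over $M$ are exactly the operators $1\otimes T'$, where $T'$ is a morphism over $N$.

Let $\cH$ be symmetric, $n\ge p+q$ and $w=w^{p,q}$. Let $(\varepsilon_a)$ be the standard basis of $\C^n$, and put
$$\omega=\varepsilon_1\otimes\cdots\otimes\varepsilon_p\otimes\bar\varepsilon_{p+1}\otimes\cdots\otimes\bar\varepsilon_{p+q}.$$
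Then $\cH_w=\bigoplus_g\cP(g)\omega\otimes\cH'$. For $e=e_{11}+\dots+e_{pp}$, each $l_i(e)$ is the identity on $\cH_w$ and each $r_j(e)$ vanishes there. Hence $\cH_w$ is orthogonal to the range of every $C_{ij}$, that is, $\cH_w\subset\cH_0$. Therefore
$$J\xi=(p!\,q!)^{-1/2}\sum_{g\in\fS_{p,q}}V(g)(\omega\otimes\xi)$$
defines a unitary operator from $\cH'$ onto $\bS(\cH)_w$. The representation $\pi_\cH$ commutes with $V$, and $\pi_\cH(u_g)(\omega\otimes\xi)=V(g)^{-1}(\omega\otimes V'(g)\xi)$. Consequently
\begin{equation}\label{J}
\begin{aligned}
\pi_\cH(u_g)J&=JV'(g),\\
\pi_\cH\bigl(\operatorname{diag}(v_1,\dots,v_n)\bigr)J&=J\prod_il_i(v_i)\prod_jr_j(v_{p+j}^*).
\end{aligned}
\end{equation}

\begin{Lm}\label{Casimir}
Let $\cH$ and $\cK$ be modules, not necessarily symmetric, of different types $(p,q)$ and $(p',q')$. Then the representations of $U(M)$ on $\cH_0$ and $\cK_0$ are disjoint. In particular, $\cH_0$ has no nonzero fixed vector if $p+q>0$.
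\end{Lm}

\begin{proof}
Suppose that $\cH_0$ and $\cK_0$ have equivalent nonzero subrepresentations. The action of the scalars gives $p-q=p'-q'$. Moreover, there are unit vectors $\xi\in\cH_0$ and $\eta\in\cK_0$ with $\|d\pi_\cH(x)\xi\|=\|d\pi_\cK(x)\eta\|$ for all $x\in M$. For a unitary $u\in M$,
\begin{multline*}
\|d\pi_\cH(u)\xi\|^2=p+q-2\operatorname{Re}\sum_{i,j}\langle\sigma_{ij}(u)\xi,\xi\rangle\\
+\sum_{i\ne i'}\langle l_i(u^*)l_{i'}(u)\xi,\xi\rangle+\sum_{j\ne j'}\langle r_j(u^*)r_{j'}(u)\xi,\xi\rangle ,
\end{multline*}
where $\sigma_{ij}(u)=l_i(u)r_j(u^*)$. Each $\sigma_{ij}$ is a representation of $U(M)$ whose space of fixed vectors is the range of $C_{ij}$.

Let $\epsilon>0$. Apply the least norm argument to the direct sum of all the $\sigma_{ij}$ of both modules. It gives a finitely supported probability measure $\nu$ on $U(M)$ such that $\|\int\sigma_{ij}(u_0)\xi\,d\nu(u_0)\|<\epsilon$ for all $i,j$, and likewise for $\eta$.

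Put $u=vu_0$, where $v$ is Haar distributed in $U(n)$ and $u_0$ is independent of $v$ with law $\nu$. The mean of $\langle\sigma_{ij}(u)\xi,\xi\rangle$ is less than $\epsilon$ in modulus. For $i\ne i'$,
$$l_i(u^*)l_{i'}(u)=l_i(u_0^*)\,l_i(v^*)l_{i'}(v)\,l_{i'}(u_0),$$
and
$$\int_{U(n)} l_i(v^*)l_{i'}(v)\,dv=\frac1n\sum_{a,b}l_i(e_{ba})l_{i'}(e_{ab}).$$
The last sum is a unitary operator, so the mean of the corresponding term is at most $1/n$ in modulus. The terms with $j\ne j'$ are treated in the same way, using $r_j(u^*)r_{j'}(u)=r_{j'}(u_0)\,r_j(v^*)r_{j'}(v)\,r_j(u_0^*)$.

Thus the mean of $\|d\pi_\cH(u)\xi\|^2$ is $p+q+O(\epsilon+1/n)$, and that of $\|d\pi_\cK(u)\eta\|^2$ is $p'+q'+O(\epsilon+1/n)$. Hence $p+q=p'+q'$, a contradiction. For the last assertion, compare $\cH$ with the $(0,0)$-module $\C$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

\begin{Lm}\label{embed}
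Let $(\pi,H)$ be a nonzero norm continuous representation, let $p,q$ be as in Lemma \ref{weights}, and let $w=w^{p,q}$. For large $n$ there is a symmetric $(p,q)$-module $\cK$ such that the subrepresentations generated by $H_w$ and by $\bS(\cK)_w$ are equivalent.
\end{Lm}

\begin{proof}
Note that $p+q\le\|d\pi\|$. Take $n\ge2\|d\pi\|+2$. By Proposition \ref{extreme}, $H_w$ is a symmetric module over $N$. Define $\cK$ by \eqref{Morita} with $\cK'=H_w$.

Proposition \ref{extreme} also applies to $\pi\oplus\bS(\cK)$. By \eqref{diag} and \eqref{J}, the operator $(\xi,\eta)\mapsto(0,J\xi)$ on $H_w\oplus\bS(\cK)_w$ commutes with the algebra $\mathcal A$ of this sum. So it commutes with the compressions of the group elements. This means that
$$\langle\pi(u)\xi,\xi'\rangle=\langle\pi_\cK(u)J\xi,J\xi'\rangle\qquad(u\in U(M),\ \xi,\xi'\in H_w).$$
Hence $\pi(u)\xi\mapsto\pi_\cK(u)J\xi$ extends to the required equivalence.
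\end{proof}

\begin{Lm}\label{cyclic}
Let $\cH$ be a symmetric $(p,q)$-module and $w=w^{p,q}$. At every level $n\ge p+q$, the subspace $\bS(\cH)_w$ is cyclic in $\bS(\cH)$.
\end{Lm}

\begin{proof}
Let $Z$ be the orthogonal complement in $\bS(\cH)$ of the subrepresentation generated by $\bS(\cH)_w$. Suppose that $Z\ne0$, and let $(p',q')$ be the pair which Lemma \ref{weights} assigns to $Z$. By Lemmas \ref{embed} and \ref{Casimir}, $(p',q')=(p,q)$. But then $w$ is a weight of $Z$ at level $n$, contrary to the definition of $Z$.
\end{proof}

By Proposition \ref{bounded} and Lemmas \ref{embed} and \ref{cyclic}, every nonzero representation of $U(M)$ contains a nonzero $\bS(\cK)$. By Zorn's lemma it is a direct sum of such representations. Collecting the modules of each type, we obtain {\bf a)}.

The first part of {\bf b)} is contained in Lemma \ref{Casimir}. Let $\cH$ and $\cK$ both be of type $(p,q)$. A morphism $\cH\to\cK$ intertwines the $C_{ij}$, so it restricts to an intertwining operator $\bS(\cH)\to\bS(\cK)$. Conversely, let $T$ be such an operator and fix $n\geq p+q$. Then $T$ maps $\bS(\cH)_w$ into $\bS(\cK)_w$. By \eqref{J}, $T'=J^{-1}TJ$ is a morphism $\cH'\to\cK'$. The operator $1\otimes T'$ is the only morphism $\cH\to\cK$ which agrees with $T$ on $\bS(\cH)_w$. By Lemma \ref{cyclic} it agrees with $T$ on all of $\bS(\cH)$. This completes the proof of Theorem \ref{main}.\qed

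\begin{Co}\label{twisted}
Let $\cH$ and $\cK$ be $(p,q)$-modules, not necessarily symmetric. Every intertwining operator $\cH_0\to\cK_0$ has a unique expression $\sum_{g\in\fS_{p,q}}T_g|_{\cH_0}$, where the bounded operators $T_g:\cH\to\cK$ satisfy
\begin{equation}\label{tw}
T_{(s,t)}\,l_i(x)=l_{s(i)}(x)\,T_{(s,t)},\qquad T_{(s,t)}\,r_j(x)=r_{t(j)}(x)\,T_{(s,t)} .
\end{equation}
Conversely, every such sum is an intertwining operator $\cH_0\to\cK_0$.
\end{Co}

\begin{proof}
Make $\widetilde\cH=\ell^2(\fS_{p,q},\cH)$ a symmetric module as follows. The group acts by left translations. At the point $(s,t)$, the $i$-th left action is $l_{s^{-1}(i)}$ and the $j$-th right action is $r_{t^{-1}(j)}$. Then $\bS(\widetilde\cH)$ consists of the constant functions with values in $\cH_0$. The morphisms $\widetilde\cH\to\widetilde\cK$ are the operators $(TF)(h)=\sum_gT_gF(hg)$ with $T_g$ as in \eqref{tw}. On constant functions they act as $\sum_gT_g$. Now apply Theorem \ref{main}\,{\bf b)}.
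\end{proof}

\section{Proof of Theorem \ref{SW}}

Let $M$ be a factor not of type ${\rm I}$. The space $\cH=L^2(M)^{\otimes k}$ is a $(k,k)$-module, with $l_i$ and $r_i$ acting on the $i$-th tensor factor. We have $\pi_\cH(u)=\fN^{\otimes k}(\Ad u)$.

Let us check that $\cH_0=L_0^{\otimes k}$. A nonzero vector of $L^2(M)$ commuting with $M$ defines a finite normal trace. So such vectors exist only in type ${\rm II}_1$, where they are the multiples of $1$. Thus $\bigcap_i\ker C_{ii}=L_0^{\otimes k}$. If $i\ne j$, then $l_i$ and $r_j$ act on different tensor factors. A nonzero vector in the range of $C_{ij}$ would therefore give a nonzero Hilbert--Schmidt operator $S$ intertwining two representations of $M$. An eigenspace of $SS^*$ would be a nonzero finite dimensional normal representation of $M$, which is impossible. Hence $C_{ij}=0$.

The disjointness assertion now follows from Lemma \ref{Casimir}. For the commutant we need a version of Sakai's theorem on the outerness of the flip \cite{Sak}.

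\begin{Lm}\label{outer}
Let $T\in M^{\overline\otimes k}$ and $i\ne j$. If $Tl_i(x)=l_j(x)T$ for all $x\in M$, then $T=0$.
\end{Lm}

\begin{proof}
Fix vector functionals on all tensor factors other than the $i$-th and the $j$-th. For $\varphi\in M_*$, let $\Phi(\varphi)\in M$ be the slice of $T$ by these functionals and by $\varphi$ on the $j$-th factor. Then $\Phi:M_*\to M$ is bounded, and $\Phi(\varphi)x=\Phi(\varphi(x\,\cdot))$. For $\varphi=\langle\,\cdot\,\xi,\eta\rangle$ and a projection $e$, this gives
$$\|\Phi(\varphi)e\|\le\|\Phi\|\,\|\xi\|\,\|e\eta\| .$$
If $\Phi(\varphi)\ne0$, there are $\epsilon>0$ and a nonzero spectral projection $e_0$ of $|\Phi(\varphi)|$ such that $\|\Phi(\varphi)e\|\ge\epsilon$ for all nonzero projections $e\le e_0$. Since $M$ has no minimal projections, such an $e$ can be chosen with $\|e\eta\|$ arbitrarily small. This is a contradiction. So all the slices vanish, and $T=0$.
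\end{proof}

Let $T_{(s,t)}\in B(\cH)$ satisfy \eqref{tw}, and put $T=\cP(t)^{-1}T_{(s,t)}$. This operator commutes with all the right actions, so it lies in $M^{\overline\otimes k}$ by the commutation theorem. It satisfies $Tl_i(x)=l_{t^{-1}s(i)}(x)T$. If $s\ne t$, then $T=0$ by Lemma \ref{outer}. If $s=t$, then $T$ is central in the factor $M^{\overline\otimes k}$, hence scalar.

By Corollary \ref{twisted}, every operator commuting with $\fN_0^{\otimes k}(\Inn M)$ is a unique linear combination of the $\cP(s)$. These operators commute with $\fN_0^{\otimes k}(\Aut M)$, so Theorem \ref{SW} is proved. Corollary \ref{irr} follows because the commutant is isomorphic to $\C[\fS_k]$.\qed

\section{The duality for the symmetric inverse semigroup and the infinite symmetric group}

We prove Theorem \ref{inverse}. Let $k\le\infty$, and let $\mathcal W$ be the von Neumann algebra generated by the $\epsilon_i$ and the finite permutations $\cP(s)$. It commutes with $\fN^{\otimes k}(\Aut M)$. For $k=\infty$ it is generated by the permutations alone. Indeed, as observed in \cite{NS}, $\epsilon_i$ is the weak limit of the transpositions $\cP((i\;j))$ as $j\to\infty$.

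For a finite set $A$ of indices put
$$P_A=\prod_{i\in A}(1-\epsilon_i)\prod_{i\notin A}\epsilon_i\in\mathcal W .$$
These projections are orthogonal and add up to $1$. The representation of $G$ on the range of $P_A$ is $\fN_0^{\otimes|A|}$. Let $T$ commute with $\fN^{\otimes k}(G)$. By Theorem \ref{SW}, each block $P_BTP_A$ is a linear combination of the operators $\cP(s)P_A$ with $s(A)=B$; in particular, it is zero if $|A|\ne|B|$. So all the blocks lie in $\mathcal W$, and hence $T\in\mathcal W$.\qed

\section{The representations of $\Aut R$}

We prove Theorem \ref{AutR}. The algebras $\mathbb M_n$ now generate $M=R$. Every automorphism agrees on $\mathbb M_n$ with an inner one, so $\Inn R$ is dense in $\Aut R$.

Let $\Pi$ be a nonzero representation of $\Aut R$, and let $\pi=\Pi\circ\Ad$ be the corresponding representation of $U(R)$. It suffices to find, for some $p$, a nonzero $U(R)$-intertwining operator from $L_0^{\otimes p}$ to $\pi$. By density, such an operator intertwines the actions of $\Aut R$. By Corollary \ref{irr}, $\Pi$ then contains some $\fN_\lambda$, and Zorn's lemma gives the decomposition.

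Let $N=\mathbb M_n'\cap R$. The group $\Ad U(N)$ fixes $\mathbb M_n$ pointwise, so for large $n$ it lies in any given neighbourhood of the identity. Hence, for some $n$, $\pi$ has a nonzero $U(N)$-fixed vector. By Theorem \ref{main}, so does some summand $\bS(\cH)$ of $\pi$, of type $(p,q)$ say. In the decomposition \eqref{Morita} the group $U(N)$ acts only on $\cH'$. So $\cH'$ contains a nonzero $U(N)$-fixed vector $\xi$.

If $p+q>0$, then Lemma \ref{Casimir}, applied to $N$, gives $C_{ij}\xi\ne0$ for some $i,j$. Forgetting $l_i$ and $r_j$, we regard $C_{ij}\cH'$ as a $(p-1,q-1)$-module. The vector $C_{ij}\xi$ is fixed in this module, since $l_i(u)r_j(u^*)=1$ on it. By induction, $p=q$, and there are a unit vector $\eta\in\cH'$ and $t\in\fS_p$ such that
$$l_i(x)\eta=r_{t(i)}(x)\eta\qquad(x\in N,\ 1\le i\le p).$$
Replacing $\eta$ by $V'(1,t)^{-1}\eta$, we may assume that $t$ is the identity.

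The function $\langle l_1(x_1)\cdots l_p(x_p)\eta,\eta\rangle$ is a normal tracial functional in each variable, so it equals $\prod_i\tr(x_i)$. Therefore
$$x_1\otimes\cdots\otimes x_p\longmapsto l_1(x_1)\cdots l_p(x_p)\eta$$
extends to an isometry $L^2(N)^{\otimes p}\to\cH'$ intertwining all the left and right actions. By \eqref{Morita} it gives an isometry $T:L^2(R)^{\otimes p}\to\cH$ with the same property over $R$. The operators $T_g=V(g)T$ are nonzero and satisfy \eqref{tw}. By Corollary \ref{twisted}, $\sum_gV(g)T$ restricts to a nonzero intertwining operator $L_0^{\otimes p}\to\cH_0$. Its range consists of $V$-fixed vectors, so it lies in $\bS(\cH)$, as required.

For property (T) we follow Bekka's argument for $U(\ell^2)$ \cite{Bek}. Write $R$ as the tensor product of copies of $\mathbb M_2$ indexed by the free group $\mathbb F_2$, and let $\mathbb F_2$ act by shifts. This group acts freely on its nonempty finite subsets. So for $k\ge1$ the restriction of $\fN_0^{\otimes k}$ to $\mathbb F_2$ is a multiple of the regular representation. By the first part, a representation of $\Aut R$ without nonzero fixed vectors restricts on $\mathbb F_2$ to a subrepresentation of such a multiple. Since $\mathbb F_2$ is not amenable, its two generators form a Kazhdan set.\qed

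\section{A smoothing property of the group $U(n)$}\label{secsmooth}

Here we prove Proposition \ref{smooth}. Put $L'=U(1)\times L$ and $K'=K\cap L'=U(1)\times U(2)$. Since $\xi$ is fixed by $U(1)$, we may regard $h$ as a smooth function on $L'$.

Let $X=e_{21}-e_{12}$ and $g_t=\exp tX$. Every $u\in K$ can be written as $k_1g_tk_2$, with $k_1,k_2\in K'$, $0\le t\le\pi/2$ and $\cos t=|u_{11}|$. In these coordinates the Haar measure of $K$ is $4\sin^3t\cos t\,dk_1\,dt\,dk_2$.

Choose a smooth $K'$-biinvariant probability density $\psi$ on $K$, supported so close to $K'$ that $(\psi*\psi^*)(g_t)=0$ for $1/2\le t\le\pi/2$. For any representation $\sigma$ of $U(n)$ put $A_\sigma=\sigma(h)\sigma(\psi)$. Since $\xi$ is $K$-fixed, $\sigma(h)\xi=A_\sigma\xi$. We have
\begin{equation}\label{AA}
A_\sigma A_\sigma^*=\sigma(h_0)\int_0^1\rho_0(t)\sigma(g_t)\,dt\;\sigma(h_0)^*,
\end{equation}
where $h_0\in C^\infty(L')$ is the right $K'$-average of $h$, and
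$$\rho_0(t)=4(\psi*\psi^*)(g_t)\sin^3t\cos t .$$

From now on $\sigma$ ranges over the irreducible representations of $U(n)$. For $r\geq0$ let $\mathcal C_r$ be the linear span of the families of operators
$$T_\sigma=\sigma(h_1)\int_0^1\rho(t)\sigma(g_t)\,dt\;\sigma(h_2),$$
where $h_1,h_2\in C^\infty(L')$, the function $\rho\in t^rC^\infty[0,1]$ vanishes near $1$, and these data do not depend on $\sigma$. Every family in $\mathcal C_r$ is bounded uniformly in $\sigma$. The family \eqref{AA} belongs to $\mathcal C_3$.

\begin{Lm}\label{derivative}
If $r\ge1$, $(T_\sigma)\in\mathcal C_r$ and $Y\in\mathfrak u(n)$, then $(d\sigma(Y)T_\sigma)\in\mathcal C_{r-1}$.
\end{Lm}

\begin{proof}
For $k\in L'$ we have $d\sigma(Y)\sigma(k)=\sigma(k)\,d\sigma(k^{-1}Yk)$. Expand $k^{-1}Yk$ in a basis of $\mathfrak u(n)$, and absorb the coefficients, which are smooth in $k$, into $h_1$. It remains to treat the case where $d\sigma(Y)$ stands between $\sigma(h_1)$ and the integral, and $Y$ belongs to a basis of our choice.

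If $Y$ is in the Lie algebra of $L'$, it is absorbed into $h_1$ by differentiation. If $Y=X$, integration by parts replaces $\rho$ by $-\rho'$; there are no boundary terms, as $\rho(0)=\rho(1)=0$.

The basis is completed by the elements $Y=ze_{b1}-\bar ze_{1b}$, where either $b\ge3$ and $z\in\{1,i\}$, or $b=2$ and $z=i$. Put
$$\kappa=1,\quad B=ze_{b2}-\bar ze_{2b}\qquad\text{or}\qquad\kappa=2,\quad B=i(e_{22}-e_{11}),$$
respectively. Then $B$ is in the Lie algebra of $L'$, and $[X,Y]=\kappa B$, $[X,B]=-\kappa Y$. Hence $g_tBg_t^{-1}=B\cos\kappa t-Y\sin\kappa t$. For $0<t\le1$ this gives
$$d\sigma(Y)\sigma(g_t)=\frac{\cos\kappa t}{\sin\kappa t}\,d\sigma(B)\sigma(g_t)-\frac1{\sin\kappa t}\,\sigma(g_t)\,d\sigma(B).$$
The function $\rho(t)/\sin\kappa t$ lies in $t^{r-1}C^\infty[0,1]$. The factor $d\sigma(B)$ is absorbed into $h_1$ in the first term and into $h_2$ in the second.
\end{proof}

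Let $(Y_a)$ be an orthonormal basis of $\mathfrak u(n)$ for an invariant inner product. The Casimir operator $-\sum_ad\sigma(Y_a)^2$ is a scalar $c_\sigma\ge0$, and $\|d\sigma(Y_a)\|^2\le c_\sigma$. Applying Lemma \ref{derivative} twice to \eqref{AA}, we find that the family $c_\sigma A_\sigma A_\sigma^*$ belongs to $\mathcal C_1$. Therefore
$$\sup_\sigma\|d\sigma(Y_a)A_\sigma\|^2\le\sup_\sigma c_\sigma\|A_\sigma A_\sigma^*\|<\infty .$$
Every representation of $U(n)$ is a direct sum of irreducible ones. So in any representation $\sigma$, the range of $A_\sigma$ lies in the domain of the generator of every one-parameter subgroup. This proves Proposition \ref{smooth}.\qed

\end{document}
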